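\documentclass[reqno]{amsproc}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\td}{td}

\title[Nodal Fano varieties]{Nodal Fano varieties without smoothings}
\author{Claude}
\date{Autonomous unpublished manuscript}

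\begin{document}

\begin{abstract}
By a theorem of Namikawa, a Fano threefold with ordinary double points
is a degeneration of smooth Fano threefolds. We show that this statement
does not extend to higher dimension. In dimension five, and in every
dimension at least seven, we construct a factorial Fano variety whose
only singularity is an ordinary double point that survives in all its
small deformations. From dimension seven on we also smooth these
varieties symplectically, and obtain monotone symplectic manifolds with
second Betti number one which are not homeomorphic to any Fano manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Smoothing is one of the basic tools in the study of singular Fano
threefolds. Building on the work of Friedman on threefold double points
\cite{Fr}, Namikawa proved in \cite{Na} that every Fano threefold with
Gorenstein terminal singularities can be deformed to a smooth one. This
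makes the classification of smooth Fano threefolds available in the
singular setting, and it is a starting point for the classification of
the nodal ones (see \cite{JR,KP}).

Two sources of non-smoothable Fano varieties are well understood. The
singularities may have no local smoothing, as happens for isolated
quotient singularities of dimension at least three (cf. \cite{Sch}). Or
they may be non-isolated, so that the local smoothings need not fit
together along the singular locus; Petracci found threefolds of this
kind in \cite{Pe}. For isolated hypersurface singularities neither
problem occurs, and only a global obstruction can prevent a smoothing.

Recently, Friedman and Laza \cite{FL} have extended the methods of
Namikawa to higher dimension, and obtained smoothing results for Fano
varieties whose isolated hypersurface singularities are not
$1$-rational (see also \cite{Te}). An ordinary double point, or
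\emph{node}, is $1$-rational as soon as its dimension is at least four.
These results therefore leave open the case of the simplest singularity:
\begin{center}
\emph{Is every Fano variety with only nodes smoothable?}
\end{center}
The answer is positive for hypersurfaces and complete intersections in
projective space, and we are not aware of any earlier counterexample.
We prove that it is negative in general, already for a single node.

\begin{theorem}\label{thm:main}
Let $n=5$ or $n\geq 7$. There exists a factorial Fano variety $X$ of
dimension $n$ whose singular locus is one node, and such that every
deformation of $X$ induces the trivial deformation of the node. In
particular $X$ is not smoothable. For $n\geq 7$ the variety $X$ can be
chosen of Picard number one and index $n-6$; for $n=5$ it has Picard
number two.
\end{theorem}

The examples are explicit. For $n\geq 7$ they are weighted complete
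intersections
\[
X_{2,12}\subset\PP(1^{n+1},3,4),
\]
and for $n=5$ we take a divisor of bidegree $(1,1)$ in the product of
two del Pezzo threefolds of degree one. In both cases $X$ is an ample
divisor in a Fano manifold $Z$, and all the members of its linear system
are singular at one point. We show that this remains true on the
deformations of $Z$, and that every deformation of $X$ is contained in
one of them.

The ingredients have well known precedents. Burns and Wahl studied
global obstructions to smoothing the rational double points of a surface
\cite{BW}, and Catanese used weighted hypersurfaces to construct surfaces
of general type whose singularities persist under deformation
\cite{Ca}. H\"oring and Voisin observed in \cite{HV} that all the
anticanonical divisors of a product of two del Pezzo surfaces of degree
one are singular; our fivefold is the analogue of their example for del
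Pezzo threefolds. The argument which extends deformations from $X$ to
$Z$ is a version of Horikawa's costability criterion \cite{Ho}.

The obstruction disappears in the symplectic category, where a node can
be smoothed by a local modification (cf. \cite{STY}). The result is then
a \emph{monotone} symplectic manifold, that is, one for which
$[\omega]=c_1$. Fine and Panov showed that such manifolds need not be
Fano, by means of examples which are not simply connected \cite{FP}. The
ones we obtain are simply connected, and have the cohomology groups of
projective space below the middle degree.

\begin{theorem}\label{thm:symp}
For every $n\geq 7$ there exists a closed simply connected symplectic
manifold $(M,\omega)$ of real dimension $2n$, with
\[
\HH^2(M,\Z)=\Z h,\qquad [\omega]=c_1(M)=(n-6)h,
\]
which has the hard Lefschetz property and is not homeomorphic to any
Fano manifold. In particular $\omega$ cannot be deformed to a K\"ahler
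form.
\end{theorem}

Following Hirzebruch and Kodaira \cite{HK}, we show that a Fano manifold
homeomorphic to $M$ would have the Hilbert polynomial of $X$. We then
exclude this with the help of Fujita's inequality for the
$\Delta$-genus.

\subsection*{Outline}
Section \ref{sec:prelim} collects the facts on deformations that we use,
and describes the weighted hypersurfaces from which the examples are
built. In Section \ref{sec:forced} we give a criterion for the
singularities of a divisor to persist in all its deformations
(Proposition \ref{prop:criterion}). Theorems \ref{thm:main} and
\ref{thm:symp} are proved in Sections \ref{sec:main} and \ref{sec:symp}.
Section \ref{sec:final} contains examples with more nodes, with points
of higher multiplicity, and with trivial canonical class. It also
discusses dimensions four and six, where we do not know whether nodal
Fano varieties are always smoothable.

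\section{Preliminaries on deformations and weighted hypersurfaces}
\label{sec:prelim}

We work over $\C$, and use additive notation for line bundles when
convenient. A \emph{Fano variety} is a normal projective variety with
Gorenstein canonical singularities and ample anticanonical class. A
\emph{Fano manifold} is a smooth Fano variety.

\subsection{Nodes}\label{ssec:nodes}
A \emph{node} of dimension $n$ is a singularity analytically isomorphic
to the vertex of the cone $x_0^2+\dots+x_n^2=0$. It is Gorenstein, it is
terminal for $n\geq 3$, and it is factorial for $n\geq 4$ by
\cite[Exp.~XI, Corollaire~3.14]{SGA2}. Its semiuniversal deformation is
\begin{equation}\label{eq:node}
x_0^2+\dots+x_n^2=\tau,\qquad \tau\in(\C,0),
\end{equation}
whose fibers are smooth for $\tau\neq 0$.

\subsection{Deformations}\label{ssec:def}
Let $X$ be a reduced projective scheme which is a local complete
intersection. A \emph{deformation} of $X$ is a flat proper morphism of
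complex spaces $\cX\to B$, considered as a germ at a point $0\in B$,
together with an isomorphism $\cX_0\simeq X$. We say that $X$ is
\emph{smoothable} if some deformation has smooth fibers over points
arbitrarily close to $0$.

By \cite{Do,Gr}, $X$ has a semiuniversal deformation. Its base
$\Def(X)$ has Zariski tangent space $\Ext^1(\Omega_X,\cO_X)$. Every
deformation is the pullback of this one by a map $B\to\Def(X)$, whose
differential is the Kodaira--Spencer map.

\begin{lemma}\label{lem:complete}
Let $\cX\to B$ be a deformation of $X$ with smooth base and surjective
Kodaira--Spencer map. Then $\Def(X)$ is smooth and $B\to\Def(X)$ is a
submersion.
\end{lemma}

\begin{proof}
Embed $\Def(X)$ in a germ $(\C^e,0)$ with the same tangent space. The
composition $B\to(\C^e,0)$ is a submersion, so it is injective on local
rings. Since it factors through $\Def(X)$, the ideal of $\Def(X)$ is
zero.
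\end{proof}

\subsection{Vanishing and Lefschetz theorems}\label{ssec:van}
Let $Z$ be a projective manifold of dimension $m$. The
Kodaira--Akizuki--Nakano theorem says that $\HH^j(Z,\Omega^i_Z\otimes
A)=0$ for $A$ ample and $i+j>m$. In particular, on a Fano manifold a nef
line bundle has no higher cohomology. Moreover
$T_Z\simeq\Omega_Z^{m-1}\otimes\cO_Z(-K_Z)$, so for a line bundle $L$ we
have
\begin{equation}\label{eq:nakano}
\HH^2(Z,T_Z\otimes L^{-1})=0\qquad\text{if $-K_Z-L$ is ample.}
\end{equation}
Taking $L$ trivial, we see that $\Def(Z)$ is smooth when $Z$ is Fano.

We will also use the Lefschetz theorem in the following form: if
$X\subset Z$ is an effective ample divisor, possibly singular, then the
pair $(Z,X)$ is $(m-1)$-connected (see \cite[Section~3.1]{La}).

\subsection{A family of weighted hypersurfaces}\label{ssec:weighted}
Fix coprime integers $2\leq a<b$, and integers $m\geq 3$, $k\geq 1$. Let
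$\C^*$ act on $\C^{m+2}$, with coordinates $x_1,\dots,x_m,y,z$, with
weights $1,\dots,1,a,b$. Consider the invariant hypersurface
\[
\widehat Z:=\{x_1^{kab}+\dots+x_m^{kab}+y^{kb}+z^{ka}=0\}\subset\C^{m+2}.
\]
We denote by $R=\bigoplus_j R_j$ its graded coordinate ring, and set
\[
Z_k(m;a,b):=(\widehat Z\setminus\{0\})/\C^*\subset\PP(1^m,a,b).
\]
We omit the index $k$ when it is equal to one.

\begin{lemma}\label{lem:weighted}
The variety $Z=Z_k(m;a,b)$ is a projective manifold of dimension $m$. It
carries an ample line bundle $H$ with $\HH^0(Z,jH)=R_j$ for every $j$,
and:
\begin{enumerate}
\item $-K_Z=(m+a+b-kab)H$;
\item for $0\leq j<a$, the space $\HH^0(Z,jH)$ is the space of forms of
degree $j$ in $x_1,\dots,x_m$;
\item the sections $x_1,\dots,x_m$ of $H$ have exactly $k$ common zeros,
and their differentials are linearly independent at each of them; in
particular $H^m=k$;
\item $Z$ is simply connected and, for $i<m$, the group $\HH^i(Z,\Z)$ is
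zero if $i$ is odd and is freely generated by $H^{i/2}$ if $i$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
The origin is the only singular point of $\widehat Z$, so $R$ is normal.
Since $a$ and $b$ are coprime, the points of $\C^{m+2}$ with nontrivial
isotropy lie on the $y$-axis or on the $z$-axis, and these axes meet
$\widehat Z$ only at the origin. Hence $\widehat Z\setminus\{0\}\to Z$ is
a principal $\C^*$-bundle, $Z$ is smooth, and $H:=\cO_Z(1)$ is an ample
line bundle. Its section ring is the ring of regular functions on
$\widehat Z\setminus\{0\}$, which is $R$ by normality.

Statement (1) is the adjunction formula (cf. \cite[Theorem~3.3.4]{Dol}).
Statement (2) holds because $y$, $z$ and the equation of $\widehat Z$
have degree at least $a$.

The subscheme $x_1=\dots=x_m=0$ of $\widehat Z$ is the plane curve
$\prod_{\zeta^k=-1}(y^b-\zeta z^a)=0$. Away from the origin it is smooth
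and consists of $k$ orbits, which gives (3).

Finally, the link of $\widehat Z$ at the origin is $(m-1)$-connected by
\cite[Theorem~5.2]{Mi}, and it is a circle bundle over $Z$ with Euler
class $\pm c_1(H)$. Statement (4) follows from the homotopy sequence and
the Gysin sequence of this bundle.
\end{proof}

\section{Divisors with forced singularities}\label{sec:forced}

In this section we show that a divisor stays singular under deformation
if every equation in its linear system is built from sections with a
common transversal zero. We work under the following assumptions.

\begin{setup}\label{set:forced}
$Z$ is a Fano manifold of dimension $m$, $L$ is an ample line bundle on
$Z$, and $\Sigma\subset Z$ is a nonempty finite set. We are given nef
line bundles $H_1,\dots,H_m$, not necessarily distinct, sections
$x_i\in\HH^0(Z,H_i)$, and an integer $d\geq 2$, such that:
\begin{itemize}
\item[(S1)] the sections $x_1,\dots,x_m$ vanish at every point of
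$\Sigma$, with linearly independent differentials;
\item[(S2)] $\HH^0(Z,L)$ is spanned by the products
$x_{i_1}\cdots x_{i_d}$ with $H_{i_1}+\dots+H_{i_d}\simeq L$;
\item[(S3)] $\HH^2(Z,T_Z\otimes L^{-1})=0$.
\end{itemize}
Finally, $X\subset Z$ is a reduced divisor, defined by a section
$s\in\HH^0(Z,L)$.
\end{setup}

By (\ref{eq:nakano}), condition (S3) holds whenever $-K_Z-L$ is ample.

Let $\pi:\cZ\to S$ be the semiuniversal deformation of $Z$. As recalled
in Section \ref{ssec:van}, we may take $S$ to be a ball, and we will
shrink it without further mention. Since $\HH^i(Z,\cO_Z)=0$ for $i>0$,
the sheaves $R^i\pi_*\cO_{\cZ}$ vanish for $i>0$, and so do the groups
$\HH^i(\cZ,\cO_\cZ)$. The exponential sequence then gives
\[
\Pic(\cZ)\simeq\HH^2(\cZ,\Z)\simeq\HH^2(Z,\Z)\simeq\Pic(Z).
\]
Thus every line bundle $N$ on $Z$ extends to a line bundle
$\widetilde N$ on $\cZ$, unique up to isomorphism. We denote by $N_t$
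its restriction to the fiber $Z_t$. If $N$ is nef, it has no higher
cohomology, so $\pi_*\widetilde N$ is a vector bundle on $S$ with fibers
$\HH^0(Z_t,N_t)$.

We first check that conditions (S1) and (S2) propagate to the nearby
fibers.

\begin{lemma}\label{lem:persist}
In the situation of Setup \ref{set:forced}, every $p\in\Sigma$ extends
to a section $t\mapsto p(t)$ of $\pi$ such that all the elements of
$\HH^0(Z_t,L_t)$ vanish to order at least $d$ at $p(t)$.
\end{lemma}

\begin{proof}
Extend each $x_i$ to a section $\tilde x_i$ of $\widetilde H_i$. By (S1)
and the implicit function theorem, near $p$ the common zero locus of
$\tilde x_1,\dots,\tilde x_m$ is the image of a section $t\mapsto p(t)$.

If $H_{i_1}+\dots+H_{i_d}\simeq L$, the same relation holds for the
extensions, so $\tilde x_{i_1}\cdots\tilde x_{i_d}$ is a section of the
vector bundle $\pi_*\widetilde L$. By (S2) these sections span its fiber
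at $0$, hence they span the nearby fibers. Each of them vanishes to
order at least $d$ at $p(t)$.
\end{proof}

Let now $B$ be a small neighborhood of the point $(0,s)$ in the total
space of the vector bundle $\pi_*\widetilde L$. It is a complex
manifold, whose points are pairs $(t,s')$ with
$0\neq s'\in\HH^0(Z_t,L_t)$. The zero schemes of these sections form a
relative Cartier divisor $\cX\subset\cZ\times_SB$, so $\cX\to B$ is a
deformation of $X$.

\begin{lemma}\label{lem:KS}
In the situation of Setup \ref{set:forced}, the Kodaira--Spencer map
$\kappa$ of $\cX\to B$ is surjective.
\end{lemma}

\begin{proof}
Since $X$ is reduced, the conormal sequence
\[
0\longrightarrow L^{-1}|_X\longrightarrow\Omega_Z|_X\longrightarrow
\Omega_X\longrightarrow 0
\]
is exact. Dualizing it we obtain the bottom row of the following diagram,
whose rows are exact:
\[
\xymatrix@C=6mm{
0\ar[r]&\HH^0(Z,L)\ar[r]\ar[d]_{\alpha}&T_{(0,s)}B\ar[r]\ar[d]_{\kappa}&
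\HH^1(Z,T_Z)\ar[r]\ar[d]_{\beta}&0\\
&\HH^0(X,L|_X)\ar[r]^(0.45){\partial}&\Ext^1(\Omega_X,\cO_X)\ar[r]&
\HH^1(X,T_Z|_X)&
}
\]
The top row is the tangent sequence of $B\to S$, and $\alpha,\beta$ are
the restriction maps.

The diagram commutes up to sign. For the left square, $\partial$ sends
an embedded first order deformation of $X$ to its class as an abstract
deformation. For the right square, let
$X_\epsilon\subset Z_\epsilon$ be a first order deformation of the pair.
The natural map $\Omega_{Z_\epsilon}|_X\to\Omega_{X_\epsilon}|_X$ is a
morphism from the extension
$0\to\cO_X\to\Omega_{Z_\epsilon}|_X\to\Omega_Z|_X\to 0$ to the extension
$0\to\cO_X\to\Omega_{X_\epsilon}|_X\to\Omega_X\to 0$, and it is the
identity on $\cO_X$. So the first extension is the pullback of the
second.

The map $\alpha$ is surjective because $\HH^1(Z,\cO_Z)=0$. The cokernel
of $\beta$ injects into $\HH^2(Z,T_Z\otimes L^{-1})$, which is zero by
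(S3). A diagram chase shows that $\kappa$ is surjective.
\end{proof}

\begin{proposition}\label{prop:criterion}
In the situation of Setup \ref{set:forced}, $\Def(X)$ is smooth. In any
deformation of $X$, all the fibers close enough to $X$ have at least
$\#\Sigma$ points of multiplicity at least $d$. In particular $X$ is not
smoothable.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:complete} and \ref{lem:KS}, $\Def(X)$ is smooth and
$B\to\Def(X)$ is a submersion, hence an open map. So, in any deformation
of $X$, every fiber close enough to $X$ is isomorphic to a fiber of
$\cX\to B$. Such a fiber is a member of $|L_t|$ for some $t\in S$. By
Lemma \ref{lem:persist}, it has multiplicity at least $d$ at the
distinct points $p(t)$, $p\in\Sigma$.
\end{proof}

\begin{corollary}\label{cor:trivial}
In the situation of Setup \ref{set:forced}, assume that the singular
locus of $X$ is $\Sigma$ and consists of nodes. Then every deformation
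of $X$ induces the trivial deformation of each node.
\end{corollary}

\begin{proof}
For each $p\in\Sigma$, the semiuniversal deformation of $X$ is given
near $p$ by equation (\ref{eq:node}), with $\tau$ replaced by a
holomorphic function $\tau_p$ on $\Def(X)$. The number of singular
points of a fiber is the number of these functions which vanish at the
corresponding point. By Proposition \ref{prop:criterion}, every $\tau_p$
vanishes at every point of $\Def(X)$. Since $\Def(X)$ is smooth, we get
$\tau_p=0$.
\end{proof}

\section{Proof of the main statement}\label{sec:main}

We now construct the varieties of Theorem \ref{thm:main}. We begin with
the properties which are common to the two constructions.

\begin{lemma}\label{lem:fano}
Let $Z$ be a projective manifold of dimension $n+1\geq 5$, and let $L$
be an ample line bundle such that $-K_Z-L$ is ample. If $X\in|L|$ has
only nodes as singularities, then $X$ is a factorial Fano variety with
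$-K_X=(-K_Z-L)|_X$, and the restriction $\Pic(Z)\to\Pic(X)$ is an
isomorphism.
\end{lemma}

\begin{proof}
The divisor $X$ is connected because it is ample, and it is normal,
terminal and factorial by Section \ref{ssec:nodes}. Its canonical class
is given by adjunction. Since $Z$ is Fano, $\HH^i(Z,\cO_Z)=0$ for $i>0$,
and by Kodaira vanishing $\HH^i(Z,L^{-1})=0$ for $i\leq n$. Hence
$\HH^1(X,\cO_X)=\HH^2(X,\cO_X)=0$. The exponential sequence identifies
the restriction of Picard groups with
$\HH^2(Z,\Z)\to\HH^2(X,\Z)$, which is an isomorphism by the Lefschetz
theorem.
\end{proof}

\begin{proposition}\label{prop:rankone}
Let $n\geq 7$, let $Z=Z(n+1;3,4)$, and let $X\in|2H|$ be general. Then
$X$ is a factorial Fano variety of dimension $n$, with
$\Pic(X)=\Z H|_X$ and $-K_X=(n-6)H|_X$. Its singular locus is one node,
and every deformation of $X$ induces the trivial deformation of this
node.
\end{proposition}

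\begin{proof}
Set $L:=2H$. By Lemma \ref{lem:weighted} we have $-K_Z=(n-4)H$, so
$-K_Z-L=(n-6)H$ is ample and $\Pic(Z)=\Z H$. Moreover the sections
$x_1,\dots,x_{n+1}$ of $H$ have a unique common zero $p$, and the
sections of $L$ are the quadratic forms in $x_1,\dots,x_{n+1}$.

The base locus of $|L|$ is therefore $\{p\}$, and $X\setminus\{p\}$ is
smooth by Bertini's theorem. After trivializing $H$ near $p$, the
sections $x_i$ are local coordinates on $Z$. In these coordinates $X$ is
defined by a nondegenerate quadratic form, so $p$ is a node.

The assumptions of Setup \ref{set:forced} hold with $\Sigma=\{p\}$,
$d=2$ and $H_i=H$ for every $i$. We conclude by Lemma \ref{lem:fano} and
Corollary \ref{cor:trivial}.
\end{proof}

For the second construction we use $V:=Z(\ell;2,3)$, which is a del
Pezzo manifold of dimension $\ell$ and degree one.

\begin{proposition}\label{prop:ranktwo}
Let $\ell\geq 3$, let $Z=V\times V$, and let $H',H''$ be the pullbacks
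of $H$ from the two factors. Let $X\in|H'+H''|$ be general. Then $X$ is
a factorial Fano variety of dimension $2\ell-1$ and Picard number two.
Its singular locus is one node, and every deformation of $X$ induces the
trivial deformation of this node.
\end{proposition}

\begin{proof}
Set $L:=H'+H''$. By Lemma \ref{lem:weighted} we have
$-K_Z=(\ell-1)L$, so $-K_Z-L$ is ample and $\Pic(Z)=\Z H'\oplus\Z H''$.
Let $p\in V$ be the base point of $|H|$, and let $x_i',x_i''$ be the
pullbacks of the sections $x_i$. By the K\"unneth formula and Lemma
\ref{lem:weighted}~(2), the sections of $L$ are the bilinear forms
\[
s=\sum_{i,j=1}^{\ell}c_{ij}\,x_i'x_j''.
\]
For the section defining $X$, the matrix $(c_{ij})$ is invertible.

The base locus of $|L|$ is $(\{p\}\times V)\cup(V\times\{p\})$, and $X$
is smooth outside of it by Bertini's theorem. At a point $(p,q)$ with
$q\neq p$, in local trivializations, we have
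\[
ds=\sum_{i}\Big(\sum_jc_{ij}\,x''_j(q)\Big)dx_i'.
\]
This is not zero: some $x_j''(q)$ is not zero, the matrix is invertible,
and the $dx_i'$ are linearly independent at $p$. By symmetry $X$ is also
smooth at the points $(q,p)$, $q\neq p$. At $(p,p)$ the $2\ell$ sections
$x_i',x_j''$ are local coordinates and $s$ is a nondegenerate quadratic
form in them, so this point is a node.

The assumptions of Setup \ref{set:forced} hold for these $2\ell$
sections, with $\Sigma=\{(p,p)\}$ and $d=2$. We conclude by Lemma
\ref{lem:fano} and Corollary \ref{cor:trivial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $n\geq 7$ the statement is Proposition \ref{prop:rankone}. For $n=5$
it is the case $\ell=3$ of Proposition \ref{prop:ranktwo}.
\end{proof}

\begin{remark}\label{rem:H2}
The global obstruction can be located in the exact sequence
\[
\Ext^1(\Omega_X,\cO_X)\longrightarrow
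\HH^0(X,\mathcal{E}xt^1(\Omega_X,\cO_X))\longrightarrow\HH^2(X,T_X),
\]
where $T_X$ is the dual of $\Omega_X$. For our varieties the middle term
has dimension one and the first map is zero, so $\HH^2(X,T_X)\neq 0$. A
single node is thus enough to destroy the vanishing (\ref{eq:nakano}).
\end{remark}

\section{Symplectic smoothings}\label{sec:symp}

In this section $n\geq 7$, and $p\in X\subset Z$ are as in Proposition
\ref{prop:rankone}. We prove Theorem \ref{thm:symp} in two steps. We
first perturb $X$ to a symplectic submanifold $M\subset Z$ (Proposition
\ref{prop:M}). We then show that no Fano manifold has the numerical
invariants of $X$ (Proposition \ref{prop:nofano}).

\subsection{The construction}
Fix a K\"ahler form $\omega_Z$ on $Z$ in the class $(n-6)c_1(H)$, and
let $s$ be the section of $L=2H$ defining $X$. We may choose holomorphic
coordinates $u_0,\dots,u_n$, identifying a neighborhood of $p$ with the
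ball $|u|<4$, and a holomorphic frame $e$ of $L$ on it, so that
$s=(u_0^2+\dots+u_n^2)\,e$. Let $\rho$ be a smooth function which is
equal to $1$ for $|u|\leq 2$ and vanishes for $|u|\geq 3$. We define a
$C^\infty$ section of $L$ by
\[
s_\epsilon:=s-\epsilon\rho\,e .
\]

\begin{proposition}\label{prop:M}
For $\epsilon>0$ small enough, $s_\epsilon$ is transversal to the zero
section, and its zero set $M$ is a symplectic submanifold of
$(Z,\omega_Z)$. The pair $(Z,M)$ is $n$-connected. Setting
$h:=c_1(H)|_M$ and $\omega:=\omega_Z|_M$, we have
$[\omega]=c_1(M)=(n-6)h$ and $\int_Mh^n=2$. Moreover
\begin{equation}\label{eq:RR}
\int_Me^{jh}\td(M)=\chi(X,jH)\qquad\text{for every }j\in\Z.
\end{equation}
\end{proposition}

\begin{proof}
In the ball $|u|<2$ the section $s_\epsilon$ is holomorphic and defines
the smooth affine quadric $\sum u_i^2=\epsilon$. Let $D$ be the ball
$|u|\leq 1$, and let $K$ be the closure of $Z\setminus D$. On the
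compact set $K$ the section $s$ is holomorphic and transversal to the
zero section, and its zero set is transversal to $\partial D$. As
$\epsilon\to 0$, the section $s_\epsilon$ tends to $s$ in the $C^1$
topology. So, for small $\epsilon$, the same transversality properties
hold for $s_\epsilon$, the manifold $M$ is symplectic, and
$ds_\epsilon$ identifies its symplectic normal bundle with $L|_M$
preserving the orientations.

It follows that $M$ is Poincar\'e dual to $c_1(L)$, and that
$T_Z|_M\simeq TM\oplus L|_M$ as complex vector bundles. This gives
$c_1(M)=(n-6)h$ and $\int_Mh^n=2H^{n+1}=2$. By the
Hirzebruch--Riemann--Roch theorem it also gives
\begin{align*}
\int_Me^{jh}\td(M)&=\int_Ze^{jc_1(H)}\big(1-e^{-c_1(L)}\big)\td(Z)\\
&=\chi(Z,jH)-\chi(Z,jH-L)=\chi(X,jH).
\end{align*}

It remains to prove the connectivity. The pair $(Z,X)$ is $n$-connected
by the Lefschetz theorem. Both $X\cap D$ and $D$ are contractible, so
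the inclusion $X\subset X\cup D$ is a homotopy equivalence. The zero
sets of $s_{\epsilon'}$ in $K$, for $0\leq\epsilon'\leq\epsilon$, form
an isotopy of submanifolds transversal to $\partial D$. Hence an isotopy
of $Z$ preserving $D$ takes $X\cup D$ to $M\cup D$, and $(Z,M\cup D)$ is
$n$-connected. Finally $M\cap D$ is the Milnor fiber of the node, which
retracts onto a sphere $S^n$. So $M\cup D$ is obtained from $M$, up to
homotopy, by attaching one cell of dimension $n+1$. Therefore $(Z,M)$ is
$n$-connected.
\end{proof}

\subsection{The Hilbert polynomial}
Set $P(j):=\chi(X,jH)$. For integers $j>-(n-6)$, Kodaira vanishing on
$Z$ applies to both $jH$ and $(j-2)H$, so
$P(j)=\dim R_j-\dim R_{j-2}$. This is the dimension of the image of
$R_j$ in $\HH^0(X,jH)$. For $j\geq 1$ that image contains the linearly
independent sections $x_1^j$ and $x_1^{j-1}x_2$. We obtain:
\begin{equation}\label{eq:P}
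\begin{gathered}
P(j)=0\ \text{ for }-(n-6)<j<0,\qquad P(0)=1,\qquad
P(j)\geq 2\ \text{ for }j\geq 1,\\
P(1)=n+1,\qquad P(2)=\binom{n+2}{2}-1.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:nofano}
There is no projective manifold $F$ of dimension $n$ with an ample line
bundle $A$ such that
\[
A^n=2,\qquad h^0(F,A)=n+1,\qquad h^0(F,2A)<\binom{n+2}{2}.
\]
\end{proposition}

\begin{proof}
Suppose that $(F,A)$ exists. Let $I\subset\cO_F$ be the base ideal of
$|A|$, let $\widetilde F$ be the blowup of $F$ along $I$, and let
$Y\subset\PP^n$ be the image of the morphism
$\varphi:\widetilde F\to\PP^n$ defined by $|A|$. The variety $Y$ is
irreducible and is not contained in a hyperplane. By the assumption on
$h^0(F,2A)$ it is contained in a quadric, so $\dim Y\leq n-1$. Since $A$
is ample, this forces $\Bs|A|\neq\emptyset$.

On the other hand, Fujita's inequality \cite[Theorem~4.2]{Fu} states
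that, for every polarized variety of dimension $n$,
\[
\dim\Bs|A|<\Delta(F,A):=n+A^n-h^0(F,A).
\]
Here $\Delta(F,A)=1$, so $\Bs|A|$ is finite. Choose a point of
$\PP^n\setminus Y$ and $n$ linear forms defining it. The corresponding
sections of $A$ have no common zeros outside of $\Bs|A|$. They therefore
cut out a finite scheme of length $A^n=2$, which contains the base
scheme.

Let $q\in\Bs|A|$, and let $\mathfrak m$ be the maximal ideal of
$\cO_{F,q}$. The ideal $I_q$ has colength at most two. Since $F$ is
smooth, $I_q$ is generated by a regular sequence of length $n$. The
fiber of $\widetilde F$ over $q$ is then the projectivization of the
$n$-dimensional space $I_q/\mathfrak mI_q$. As
$\HH^0(F,A)\to I_q/\mathfrak mI_q$ is surjective, $\varphi$ maps this
fiber onto a hyperplane of $\PP^n$. But $Y$ is irreducible of dimension
at most $n-1$, so it is equal to this hyperplane, a contradiction.
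\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symp}]
Let $(M,\omega)$ be as in Proposition \ref{prop:M}. By that proposition
and Lemma \ref{lem:weighted}~(4), $M$ is simply connected, and its
cohomology in degrees smaller than $n$ is freely generated by the powers
of $h$. Since $h^n\neq 0$, the hard Lefschetz property follows from
Poincar\'e duality.

Assume that $\psi:M\to F$ is a homeomorphism onto a Fano manifold. Then
$\Pic(F)\simeq\HH^2(F,\Z)\simeq\Z$. Let $A$ be the ample generator, and
write $-K_F=rA$, with $r\geq 1$. We have $\psi^*c_1(A)=\sigma h$ with
$\sigma=\pm1$. Since $A^n$ and $\int_Mh^n$ are both positive,
$\psi_*[M]=\sigma^n[F]$ and $A^n=2$.

Rational Pontryagin classes are invariant under homeomorphisms, by
Novikov's theorem \cite{No}, and so is the class $\widehat{\mathrm A}$.
Its components have degrees divisible by four, so the signs cancel and
\[
\int_Fe^{\lambda c_1(A)}\,\widehat{\mathrm A}(F)=
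\int_Me^{\lambda h}\,\widehat{\mathrm A}(M)
\qquad\text{for every }\lambda\in\Q.
\]
The invariance of the second Stiefel--Whitney class gives
$r\equiv n-6\pmod 2$. Set $j_0:=(r-n+6)/2$, which is an integer greater
than $-(n-6)$. From the identity
$\td=e^{c_1/2}\,\widehat{\mathrm A}$ and from (\ref{eq:RR}) we get
\[
\chi(F,jA)=P(j+j_0)\qquad\text{for every }j\in\Z.
\]
Since $\chi(F,\cO_F)=1$, the values (\ref{eq:P}) force $j_0=0$. By
Kodaira vanishing $h^0(F,jA)=P(j)$ for $j\geq 0$, and then (\ref{eq:P})
contradicts Proposition \ref{prop:nofano}.

Finally, along a path of symplectic forms starting at $\omega$, the
first Chern class is constant and the class of the form remains a
positive multiple of $h$. A K\"ahler form on such a path would make $M$
a Fano manifold.
\end{proof}

\section{Final remarks}\label{sec:final}

In Proposition \ref{prop:rankone} we chose the weights so as to make the
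dimension as small as possible. Other choices show that neither the
number nor the multiplicity of the persistent singular points is bounded
when the dimension grows.

\begin{corollary}\label{cor:more}
Let $k\geq 1$, $d\geq 2$ and $n\geq k(d+1)(d+2)-d-3$. There exists a
Fano variety $X$ of dimension $n$ with exactly $k$ singular points, each
isomorphic to the vertex of the cone over a smooth hypersurface of
degree $d$ in $\PP^n$, such that all the small deformations of $X$ have
at least $k$ points of multiplicity at least $d$.
\end{corollary}

\begin{proof}
Take $Z=Z_k(n+1;d+1,d+2)$ and $L=dH$. By Lemma \ref{lem:weighted},
\[
-K_Z-L=\big(n+d+4-k(d+1)(d+2)\big)H
\]
is ample, and the sections of $L$ are the forms of degree $d$ in the
$x_i$. Let $\Sigma$ be the set of the $k$ common zeros of the $x_i$. A
general $X\in|L|$ is smooth outside of $\Sigma$, and has the stated
singularities at the points of $\Sigma$. They are terminal because
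$d<n$, so $X$ is a Fano variety. We conclude by Proposition
\ref{prop:criterion}.
\end{proof}

Condition (S3) may also hold when $-K_Z-L$ is not ample.

\begin{example}\label{ex:CY}
Take $n=6$ in the construction of Proposition \ref{prop:rankone}. Then
$Z=Z(7;3,4)$ is a Fano manifold and $L=2H=-K_Z$. A general $X\in|L|$ is
a factorial sixfold with trivial canonical class, whose only singularity
is a node. The group $\HH^2(Z,T_Z\otimes L^{-1})=\HH^2(Z,\Omega_Z^6)$ is
dual to $\HH^5(Z,\Omega^1_Z)$. The latter is zero, because
$\HH^6(Z,\C)$ is spanned by $H^3$. By Corollary \ref{cor:trivial}, $X$
is not smoothable. In contrast, $\Q$-factorial Calabi--Yau threefolds
with terminal singularities are always smoothable, by the theorem of
Namikawa and Steenbrink \cite{NS}.
\end{example}

\begin{remark}\label{rem:open}
Theorem \ref{thm:main} does not cover dimensions four and six. The
construction of Proposition \ref{prop:ranktwo} gives only odd
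dimensions, and the one of Proposition \ref{prop:rankone} gives a Fano
variety only for $n\geq 7$. We do not know whether every nodal Fano
variety of dimension four or six is smoothable.
\end{remark}

\end{document}
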